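# Replica-diagonal correlations in the ground state of the Sachdev-Ye-Kitaev model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the replica-diagonal saddle point describes the exact ground state of the Sachdev-Ye-Kitaev model, for every fixed even interaction order $q\ge4$. As $N\to\infty$, the matrix of two-point functions $G_{ij}(\tau)$ converges in normalized Hilbert–Schmidt norm to $g(\tau)\delta_{ij}$, where $g$ solves the zero-temperature Schwinger–Dyson equation. The convergence is uniform in Euclidean time. The spectral function has the same limit in every eigenstate with subextensive excitation energy. The proof rests on a Dyson equation that holds in operator norm, and hence in states that depend arbitrarily on the disorder. At temperatures down to an inverse power of $N$ we also prove that the site non-local correlator is Gaussian on the scale $N^{-(q-1)/2}$.

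## 1 Introduction

The usual solution of the Sachdev-Ye-Kitaev (SYK) model [1] assumes a saddle point that is diagonal in replica space. The saddle point equations also have off-diagonal solutions [2], and the possibility of a glass at low temperature has been examined repeatedly [3,4].

Wang, Bagrets, Chudnovskiy and Kamenev [5] tested this assumption on the disorder moments of the ground-state Green's function. For $q=4$ and $N\le32$ they found that the site-local moments factorize. They also found that the site non-local moments $\mathcal D_{2p}$ behave roughly as $(2p-1)!!\,N^{-3p}$. Both observations favor the diagonal saddle.

Rigorous results have appeared since then. Anschuetz, Chen, Kiani and King [6] proved that thermal correlators concentrate for $\beta\ll N^{(q-2)/4}$. The free energy was found at high temperature in [7], and at every fixed temperature by He [8], who also obtained the ground-state energy. He identifies the Green's function at fixed $\beta$, in an annealed model with auxiliary sources. Thermal expectations of individual samples are computed at constant temperature in [9]; see also [10]. The non-local variance $N^{1-q}$ is known diagrammatically [11], and Swingle [12] has developed a diagrammatic expansion for single samples. To our knowledge, none of these works controls correlation functions in the ground state, which is the setting of [5]. The difficulty is that the ground state is an extremely sensitive function of the couplings.

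Our aim is to treat that case. We never differentiate the state with respect to the couplings. We derive the Dyson equation as an identity between operators, and then use only the fact that the energy of the state cannot be lowered appreciably. A second theorem establishes the size and the Gaussian statistics seen in [5], at polynomially low temperature.

Section 2 defines the model and states the results. Section 3 derives the operator Dyson equation. Sections 4 and 5 treat the site-local and site non-local correlation functions, and section 6 concludes. Appendices A–D contain the estimates.

## 2 Model and definitions

Fix an even $q\ge4$, put $r=q-1$, and let $N$ be even. With $\{\chi_i,\chi_j\}=2\delta_{ij}$, the Hamiltonian is

$$H=i^{q/2}\sum_{i_1<\dots<i_q}J_{i_1\dots i_q}\chi_{i_1}\cdots\chi_{i_q},\qquad \mathbb E J_I^2=\sigma^2=\frac{r!}{4N^{r}}. \tag{1}$$

The couplings are independent centered Gaussians, extended antisymmetrically in their indices. Their law is $O(N)$ invariant. We write $E_0$ for the ground-state energy, $L=[H,\cdot\,]$ and $\chi_i(\tau)=e^{\tau L}\chi_i$. Traces over the Hilbert space and over sites are denoted by Tr and tr. Constants may depend on $q$ and on any fixed order or exponent, but not on $N$.

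A *stationary state* is a mixture $\rho=\sum_ap_a|a\rangle\langle a|$ of eigenstates. Its spectral measure is the positive matrix-valued measure

$$\mu_{ij}=\sum_{a,b}p_a\langle a|\chi_i|b\rangle\langle b|\chi_j|a\rangle\,\delta_{E_b-E_a},\qquad G_{ij}(\tau)=\langle\chi_i(\tau)\chi_j\rangle=\int e^{-\tau x}d\mu_{ij}(x).$$

For a Laplace transform $h(\tau)=\int e^{-\tau x}d\nu(x)$ of a measure on $[0,\infty)$, the sine transform is $\hat h(\omega)=\int\frac{\omega}{\omega^2+x^2}d\nu(x)$. The replica-diagonal saddle point equation at zero temperature is

$$1/\hat g(\omega)=\omega+\widehat{g^{\,r}}(\omega),\qquad\omega>0. \tag{2}$$

**Theorem 1.** Exactly one probability measure $\mu_*$ on $[0,\infty)$ has a Laplace transform $g$ that solves (2). Let $f$ be bounded and continuous on $\mathbb R$, and let $\delta_N\to0$. Then, in probability,

$$\sup_\rho\ \frac1N\sum_{i,j}\Big|\int f\,d\mu_{ij}-\delta_{ij}\int f\,d\mu_*\Big|^2\longrightarrow0. \tag{3}$$

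The supremum runs over all stationary states with $\operatorname{Tr}\rho H\le E_0+\delta_NN$.

**Corollary 2.** For any choice of ground state, in probability,

$$\sup_{\tau\ge0}\frac1N\sum_{i,j}|G_{ij}(\tau)-\delta_{ij}g(\tau)|^2\longrightarrow0. \tag{4}$$

If the choice is $SO(N)$ covariant, as the normalized projector on the ground space is, then for every integer $p\ge1$, uniformly in $\tau\ge0$,

$$\mathbb E\,G_{11}(\tau)^p\to g(\tau)^p,\qquad \mathcal D_{2p}(\tau):=\mathbb E\,[G_{12}(\tau)G_{21}(\tau)]^p=o(N^{-p}). \tag{5}$$

The off-diagonal saddles considered in [5] would give $\mathcal D_{2p}$ of order one. Equation (4) also excludes the much weaker order $\mathcal D_2\asymp1/N$, which does occur for $q=2$. Thus the Edwards–Anderson parameter $N^{-1}\sum_{i\ne j}|G_{ij}(\tau)|^2$ vanishes at all times.

For the second result define $T_{ij}=4\sum_AJ_{iA}J_{jA}$, where $A$ runs over increasing $r$-tuples. Let $\|\cdot\|_{L^p}$ denote the norm with respect to the disorder.

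**Theorem 3.** Fix $\delta>0$. Let $G$ be the Green's function of the Gibbs state, with $\beta\ge1$ and $\varepsilon:=\beta N^{-(q-2)/4}\le N^{-\delta}$. There is a deterministic real function $c=c_{N,\beta}$ such that, for $0\le\tau\le\beta$ and $2\le p<\infty$,

$$\|G_{11}(\tau)-\mathbb EG_{11}(\tau)\|_{L^p}\le C\varepsilon^2,\qquad \|G_{12}(\tau)-c(\tau)T_{12}\|_{L^p}\le C\varepsilon^3N^{-1/2}. \tag{6}$$

Moreover $|c|\le C\beta^2$ and $c(0)=0$. For large $N$, $c'(0)\le-c_0$, where $c_0>0$ depends only on $q$.

The variable $T_{12}$ is a sum of $\binom{N-2}{r}$ independent products of two Gaussians, so it has asymptotically Gaussian moments. Therefore

$$\Big(\frac{\mathcal D_{2p}(\tau)}{(2p-1)!!}\Big)^{1/2p}=(1+o(1))\,|c(\tau)|\sqrt{\frac{r!}{N^{r}}}+O(\varepsilon^3N^{-1/2}). \tag{7}$$

The error is $o(N^{-r/2})$ when $\beta\ll N^{(q-2)/12}$. For $q=4$ this gives the $N^{-3}$ law of [5] for $\beta\ll N^{1/6}$. For $q\ge16$ the range includes times $\tau\gg N$.

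## 3 Dyson equation in an arbitrary state

For a finite family of operators $X=(X_\alpha)$ put

$$|X|^2=\max\Big(\Big\|\sum X_\alpha^*X_\alpha\Big\|,\ \Big\|\sum X_\alpha X_\alpha^*\Big\|\Big).$$

Then $\|\sum X_\alpha Y_\alpha\|\le|X|\,|Y|$. For a random number $Y$, we write $Y\prec N^a$ if $\|Y\|_{L^p}\le C_pN^a$ for every finite $p$.

A *diagram* is a fixed forest whose internal vertices have degree $q$. Each edge carries a site index, and each internal vertex carries the corresponding factor $J$. A leaf is either free or carries the Majorana operator with the index of its edge. The Majoranas are multiplied in a prescribed, arbitrary order. All indices other than those of free leaves are summed. A single edge with two free leaves stands for $\delta_{ij}$.

A component is *closed* if it has no free leaf, and *open* otherwise. The *weight* $w$ of a diagram is the number of closed components plus half the number of open ones.

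**Lemma 4.** A diagram $X$, viewed as a family indexed by its free leaves, satisfies $|X|\prec N^w$.

The proof is in appendix A. We use the lemma together with two rules.

First, with $\mathbf k=(k_1,\dots,k_r)$ and $\chi_{\mathbf k}=\chi_{k_1}\cdots\chi_{k_r}$,

$$L\chi_i=\kappa\sum_{\mathbf k}J_{i\mathbf k}\chi_{\mathbf k},\qquad\kappa=-2i^{q/2}/r!. \tag{8}$$

Since $L$ is a derivation, $L^n\chi_i$ is a combination of connected diagrams with one free leaf and an odd number of Majoranas. Closed components contain an even number of Majoranas.

Second, exchanging adjacent Majoranas of different components produces a sign, plus a diagram in which those components are joined. Joining lowers the weight by one if either component is closed. In particular, the graded commutator of two connected diagrams is a combination of connected diagrams.

It follows that $\|H\|\prec N$, and that the collective operators

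$$\mathcal G_{ab}=\frac1N\sum_i(L^a\chi_i)(L^b\chi_i)$$

satisfy

$$\|\mathcal G_{ab}\|\prec1,\qquad\|[\mathcal G_{ab},\mathcal G_{cd}]\|\prec N^{-1},\qquad L\mathcal G_{ab}=\mathcal G_{a+1,b}+\mathcal G_{a,b+1}. \tag{9}$$

Also $\mathcal G_{ab}^*=(-1)^{a+b}\mathcal G_{ba}$.

In the rest of this section, functions of $t$ and $u$ are formal power series, and estimates refer to each coefficient. Define

$$\mathcal G(t,u)=\frac1N\sum_i\chi_i(t)\chi_i(u),\qquad \Sigma(t,u)=\tfrac12\big[\mathcal G(t,u)^r+\mathcal G(u,t)^r\big],\qquad R_{ij}(t)=\tfrac12\{\chi_i(t),\chi_j\}.$$

For a matrix of operators we use the norm

$$\|X\|_*=\frac1N\sup_{\|B\|\le1}\Big\|\sum_{i,j}B_{ij}X_{ij}\Big\|,$$

where $B$ runs over complex $N\times N$ matrices. In every state, the trace norm of the matrix $(\langle X_{ij}\rangle)$ is at most $N\|X\|_*$.

**Proposition 5.**

$$\mathbb E\,\Big\|\partial_tR(t)-\int_0^tR(u)\Sigma(t,u)\,du\Big\|_*\le CN^{-1/4}. \tag{10}$$

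*Proof.* Put $\nabla_{i\mathbf k}=\sum_I\mathbb E[J_{i\mathbf k}J_I]\,\partial/\partial J_I$, and split (8) as

$$\partial_t\chi_i(t)=\eta_i(t)+\kappa\sum_{\mathbf k}\nabla_{i\mathbf k}\chi_{\mathbf k}(t),\qquad \eta_i(t)=\kappa\sum_{\mathbf k}(J_{i\mathbf k}-\nabla_{i\mathbf k})\chi_{\mathbf k}(t).$$

Duhamel's formula gives

$$\nabla_{i\mathbf k}\chi_{\mathbf k}(t)=i^{q/2}\sigma^2\int_0^t\big[(\chi_i\chi_{\mathbf k})^{\rm as}(u),\chi_{\mathbf k}(t)\big]\,du,$$

where "as" denotes the normalized antisymmetrization of the $q$ factors.

After summation over $\mathbf k$, both terms of the commutator consist of diagrams with one open and $r$ closed components. Bring the open component to the left, and make each closed component contiguous without changing its internal order. By the second rule,

$$\sum_{\mathbf k}\big[(\chi_i\chi_{\mathbf k})^{\rm as}(u),\chi_{\mathbf k}(t)\big]=(-1)^{r(r-1)/2}\,2N^r\chi_i(u)\Sigma(t,u)+\text{diagrams of weight }r-\tfrac12.$$

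Since $\kappa\, i^{q/2}\sigma^2(-1)^{r(r-1)/2}\,2N^r=1$, we obtain

$$\partial_t\chi_i(t)=\eta_i(t)+\int_0^t\chi_i(u)\Sigma(t,u)\,du+\mathcal E_i(t),\qquad|\mathcal E|\prec N^{-1/2}.$$

Take the anticommutator with $\chi_j/2$. The integrand becomes $R_{ij}(u)\Sigma+\frac12\chi_i(u)[\Sigma,\chi_j]$, and $|[\Sigma,\chi]|\prec N^{-1/2}$ by Lemma 4. A matrix of the form $X_iY_j$ has $*$-norm at most $|X||Y|/N$. Hence the terms containing $[\Sigma,\chi_j]$ or $\mathcal E_i$ are $\prec N^{-1}$. Appendix B shows that the remaining term obeys $\mathbb E\|(\{\eta_i,\chi_j\})\|_*\le CN^{-1/4}$. ∎

## 4 Site-local correlation functions

Lemma 4 and Proposition 5 comprise countably many estimates. By Markov's inequality and a union bound, they all hold simultaneously, with constants independent of $N$, on an event of probability as close to one as we wish. It therefore suffices to prove (3) along a deterministic sequence of realizations that obey these bounds, for an arbitrary sequence of admissible states. We may pass to subsequences freely.

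Call a sequence of states *low-lying* if $\langle H\rangle-E_0=o(N)$. Stationarity is not required here. Such sequences have three properties. The first two express passivity [13], with the second-order error controlled by double commutators as in [14]. The third is in the spirit of [15].

**(i) $\langle\mathcal G_{a+1,b}+\mathcal G_{a,b+1}\rangle\to0$.**

Let $W$ be the Hermitian or the anti-Hermitian part of $N\mathcal G_{ab}$, the latter divided by $i$. The operator $[W,[W,H]]$ is a combination of connected closed diagrams, so its norm is $O(N)$. For real $s$,

$$E_0\le\langle e^{isW}He^{-isW}\rangle\le\langle H\rangle+s\langle i[W,H]\rangle+Cs^2N.$$

Divide by $N$, let $N\to\infty$, and then let $s\to0$ from either side.

**(ii) For a real polynomial $p$ and $c_i=p(L)\chi_i$, $\ \liminf N^{-1}\operatorname{Re}\sum_i\langle c_i^*Lc_i\rangle\ge0$.**

The Lindblad generator

$$\mathcal LX=\tfrac12\sum_i\big(c_i^*[X,c_i]+[c_i^*,X]c_i\big)$$

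maps connected closed diagrams to combinations of such diagrams. Thus $\|\mathcal L^2H\|\le CN$. The semigroup $e^{s\mathcal L}$ is unital and positive, so for $s\ge0$,

$$E_0\le\langle e^{s\mathcal L}H\rangle\le\langle H\rangle+s\langle\mathcal LH\rangle+Cs^2N.$$

The claim follows because $\langle\mathcal LH\rangle=\operatorname{Re}\sum_i\langle c_i^*Lc_i\rangle$.

**(iii) If $P$ is a polynomial in the $\mathcal G_{ab}$ and $\liminf\langle P^*P\rangle>0$, then $P\rho P^*/\langle P^*P\rangle$ is low-lying.**

Put $K=H-E_0$, so that $0\le K\le CN$. By (9), $\|[K,P]\|\le C$. Therefore

$$\langle P^*KP\rangle\le C+\|P\|^2\langle K^2\rangle^{1/2}\le C+C(N\langle K\rangle)^{1/2}=o(N).$$

We now pass to the limit. By (9), the operators $\mathcal G_{ab}$ and their adjoints are bounded and commute asymptotically. Along a subsequence, their joint moments converge to those of a probability measure $\Pi$ on a product of compact discs, with coordinates $G_{ab}$.

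By (iii), properties (i) and (ii) hold for every reweighted measure $|P|^2d\Pi$. Polynomials are dense in the continuous functions, so these properties hold pointwise, $\Pi$-almost everywhere.

Fix such a point. Property (i) gives $G_{ab}=(-1)^am_{a+b}$, where $m_k=G_{0k}$ is real and $m_0=1$. Positivity of $\sum_i c_i^*c_i$ and property (ii) give

$$\sum_{a,b}p_ap_b\,m_{a+b}\ge0,\qquad\sum_{a,b}p_ap_b\,m_{a+b+1}\ge0$$

for all real polynomials $p$. By Stieltjes' theorem, the $m_k$ are the moments of a probability measure on $[0,\infty)$. Let $\nu_k$ be the moments of its $r$-fold convolution.

At this point the series $\Sigma(t,u)$ equals $\sum_{k\text{ even}}\nu_k(t-u)^k/k!$. The series

$$N^{-1}\operatorname{tr}R(t)=\tfrac12[\mathcal G(t,0)+\mathcal G(0,t)]$$

equals $\sum_{k\text{ even}}m_kt^k/k!$. Choosing $B=\mathbb 1$ in (10) gives, for even $k$,

$$m_{k+2}=\sum_{\substack{a+b=k\\ a,b\text{ even}}}m_a\nu_b. \tag{11}$$

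Appendix C shows that (11) forces the measure to have an exponential moment and to solve (2). It also shows that the solution $\mu_*$ of (2) is unique and has no atom at zero. This proves the first assertion of Theorem 1, and shows that $\Pi$ is a point mass.

Consequently, every polynomial in the $\mathcal G_{ab}$ has a deterministic limiting expectation, the same for all low-lying sequences. In a stationary state, the moments of $N^{-1}\operatorname{tr}\mu$ are $\langle\mathcal G_{0k}\rangle$. Since $\mu_*$ is determined by its moments,

$$N^{-1}\operatorname{tr}\mu\longrightarrow\mu_*\quad\text{weakly}. \tag{12}$$

## 5 Site non-local correlation functions

Let $R^{(k)}$ be the $k$-th derivative of $R$ at zero, so that $R^{(0)}=\mathbb 1$. Induction in (10) gives polynomials $P_k$, independent of $N$, with

$$\|R^{(k)}-\mathbb 1\,P_k(\mathcal G)\|_*\to0. \tag{13}$$

This holds without reference to any state.

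In a stationary state, introduce the positive matrix measure

$$\varrho(dx)=\tfrac12[\mu(dx)+\mu^T(-dx)].$$

Its total mass is $\mathbb 1$, and $\langle R^{(k)}_{ij}\rangle=\int x^kd\varrho_{ji}$. Let $\varrho_*$ be the symmetrization of $\mu_*$. By (13) and section 4, for a low-lying stationary sequence,

$$\frac1N\Big\|\int x^kd\varrho-\mathbb 1\int x^kd\varrho_*\Big\|_1\to0,$$

where $\|\cdot\|_1$ is the trace norm.

Take any matrices $0\le B_N\le\mathbb 1$ with $N^{-1}\operatorname{tr}B_N\to b$. The positive measures $N^{-1}\operatorname{tr}(B_N\varrho)$ converge in moments, and hence weakly, to $b\varrho_*$. For real, bounded, continuous $f$, choose $B_N$ to be the projector on the positive or on the negative eigenvalues of $\int f\,d\varrho-\mathbb 1\int f\,d\varrho_*$. This gives

$$\frac1N\Big\|\int f\,d\varrho-\mathbb 1\int f\,d\varrho_*\Big\|_1\to0. \tag{14}$$

To recover $\mu$, suppose first that $f$ vanishes on $(-\infty,0]$. We have

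$$\int f\,d\mu=2\int f\,d\varrho-\int f(-x)\,d\mu^T(x).$$

The last term has trace norm $o(N)$ by (12), and $2\int f\,d\varrho_*=\int f\,d\mu_*$. So (14) holds with $\mu,\mu_*$ in place of $\varrho,\varrho_*$.

A general $f$ can be cut off continuously below a small $x_0>0$. By (12), the limiting error in normalized trace norm is at most $2\|f\|_\infty\mu_*([0,x_0])$, which tends to zero with $x_0$.

Finally, $\mu\le2\varrho$, so all these matrices have bounded operator norm. Convergence in normalized trace norm therefore implies (3). This proves Theorem 1. ∎

*Proof of Corollary 2.* In a ground state, $\mu$ is supported on $[0,\infty)$. Theorem 1 with $f(x)=e^{-\tau\max(x,0)}$ gives convergence at each $\tau$.

The positive matrix $G(\tau)$ decreases with $\tau$. For $\tau_1\le\tau\le\tau_2$ we thus have

$$\|G(\tau)-G(\tau_1)\|_1\le\operatorname{tr}G(\tau_1)-\operatorname{tr}G(\tau_2).$$

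Since $g$ is continuous and tends to zero, a finite grid of times gives (4).

For a covariant state, $X=G(\tau)-g(\tau)\mathbb 1$ has an $SO(N)$ invariant law, and $\|X\|\le3$. By (4), $\mathbb E\|Xe_1\|^2\to0$ uniformly in $\tau$, which gives the first part of (5). Averaging over the rotations that fix $e_1$ gives

$$\mathbb E|G_{21}|^{2p}\le C_pN^{-p}\,\mathbb E\|Xe_1\|^{2p}=o(N^{-p}).$$

As $G$ is Hermitian, the left side is $\mathcal D_{2p}$. ∎

Theorem 3 is proved in appendix D.

## 6 Conclusions

The ground state of the SYK model has the Green's function of the replica-diagonal saddle point, and it has no Edwards–Anderson order. The same spectral function is found in every eigenstate of subextensive excitation energy. In particular, the limits $N\to\infty$ and $\beta\to\infty$ of the spectral function may be taken in either order, or together.

Some of the numerical findings of [5] remain unproved. Theorem 1 gives no rate, and its error is additive, so it does not resolve the $\tau^{-3/2}$ tail. The sharp scale $N^{-(q-1)}$ is established in the temperature range of Theorem 3, but not in the ground state. We also have not computed the profile $c(\tau)$ in closed form.

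## A Norm of a diagram

**Ordering of the Majoranas.** For arbitrary matrix coefficients $T_{\mathbf k}$,

$$\Big\|\sum T_{\mathbf k}\otimes\chi_{k_1}\cdots\chi_{k_f}\Big\|\le C_f\Big\|\sum T_{\mathbf k}\otimes\chi_{k_1}\otimes\cdots\otimes\chi_{k_f}\Big\|. \tag{15}$$

By a Jordan–Wigner transformation, the norm on the right equals that of $\sum T_{\mathbf k}\otimes\chi^1_{k_1}\cdots\chi^f_{k_f}$, with $f$ mutually anticommuting copies. Realize these copies as $\chi^m_k=a\chi_k+\zeta^m_k$. Here the $\zeta$ anticommute with the $\chi$, and $\{\zeta^m_k,\zeta^n_l\}=2\delta_{kl}(\delta_{mn}-a^2)$.

Take the partial expectation in the even quasi-free state with

$$\langle\zeta^m_k\zeta^n_l\rangle=\delta_{kl}\big(\delta_{mn}-a^2+ib\,\operatorname{sgn}(n-m)\big).$$

This covariance is positive for real $a,b$ with $a^2,|b|\le1/2f$, and the partial expectation is a contraction.

By Wick's theorem, the result is a polynomial in $(a,b)$ of degree at most $f$. It is bounded on this rectangle by the norm on the right of (15). Lagrange interpolation bounds it at $(a,b)=(1,-i)$, at the cost of a factor $C_f$. At that point all contractions vanish, and the polynomial equals the operator on the left of (15).

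**Decoupling.** Let $\gamma=J/\sigma$, and let $\gamma'$ be an independent copy. Let $U_I(\gamma)$ and $F(\gamma)$ be polynomials of degree at most $d$, with values in any normed space. Then

$$\Big\|\sum_I(\gamma_I-\partial_I)U_I\Big\|_{L^p}\le(d+1)\Big\|\sum_I\gamma'_IU_I(\gamma)\Big\|_{L^p},\qquad \|\gamma'\cdot\partial F\|_{L^p}\le d\,\|F\|_{L^p}. \tag{16}$$

To see this, rotate the pair $(\gamma,\gamma')$ by an angle $\theta$, which preserves its law. Then $\sum\gamma'_IU_I(\gamma)$ and $F(\gamma)$ become trigonometric polynomials in $\theta$ with constant $L^p$ norm. Apply Bernstein's inequality to their derivatives at $\theta=0$, and in the first case average over $\gamma'$.

An independent copy $J'$ can be written as $\sigma(q!)^{-1/2}\sum_\pi\operatorname{sgn}(\pi)\,Z\circ\pi$, where $Z$ is a tensor of independent standard Gaussians. By the triangle inequality, we may replace $J'$ with $\sigma Z$ in upper bounds.

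**Proof of Lemma 4.** By (15), applied to rows and to columns, we may put every Majorana in its own tensor factor. The norm then factorizes over components. All entries are now Hermitian.

It suffices to prove $|\xi|\prec\sqrt N$ for a tree $\xi_i$ with exactly one free leaf. Indeed, a closed tree has the form $\sum_i\chi_i\otimes\xi_i$, with norm at most $\sqrt N|\xi|$. Attaching a Majorana to an additional free leaf cannot decrease the norm, as one sees by taking the partial trace over the new factor.

We use induction on the number of vertices. The case $\xi=\chi$ is clear. Otherwise,

$$\xi_i=\sum_{\mathbf k}(J_{i\mathbf k}-\nabla_{i\mathbf k})W_{\mathbf k}+\sum_{\mathbf k}\nabla_{i\mathbf k}W_{\mathbf k},\qquad W_{\mathbf k}=\xi^1_{k_1}\otimes\cdots\otimes\xi^r_{k_r},$$

with smaller trees $\xi^m$.

For the first sum, (16) reduces the problem to $X_i=\sigma\sum_{\mathbf k} Z_{i\mathbf k}W_{\mathbf k}$. Given $J$, these operators are independent, and $v:=\sigma|W|\prec1$.

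Each Wick pairing in $\mathbb E_ZX_i^{2n}$ is a product of $n$ rows and $n$ columns, each of norm at most $v$. Thus $\|\mathbb E_ZX_i^{2n}\|\le(2n-1)!!\,v^{2n}$, and $\|\mathbb E_Ze^{X_i^2/4v^2}\|\le\sqrt2$. Iterating the Golden–Thompson inequality, as in [16], gives

$$\mathbb E_Z\operatorname{Tr}\exp\Big(\sum_iX_i^2/4v^2\Big)\le e^{CN},$$

since the dimension is $e^{O(N)}$. Hence $|X|\prec\sqrt N$.

In the second sum, consider the term in which the derivative acts on $\xi^1$; the others are alike. It has the form $\sigma\sum_{\mathbf k}P_{\mathbf k}D_{i\mathbf k}$, where

$$P_{\mathbf k}=\xi^2_{k_2}\otimes\cdots\otimes\xi^r_{k_r},\qquad D_{i\mathbf k}=\pm\,\partial\xi^1_{k_1}/\partial\gamma_{\{i,\mathbf k\}},$$

and $D_{i\mathbf k}=0$ if an index repeats. These factors commute, so the norm of this term is at most $\sigma|P||D|$.

Including the idle index $k_1$, we have $|P|\prec N^{r/2}$. By (16) and the induction hypothesis,

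$$|D|^2\le q!\,\mathbb E_{\gamma'}|\gamma'\cdot\partial\xi^1|^2\prec N.$$

The term is therefore $\prec\sqrt N$. ∎

## B The noise term

Apply (16) with the norm $\|\cdot\|_*$. A coefficient of $\{\eta_i(t),\chi_j\}$ is then controlled by finitely many matrices

$$X_{ij}=\sigma\sum_{\mathbf k}Z_{i\mathbf k}Y_{\mathbf kj},\qquad Y_{\mathbf kj}=\{\xi^1_{k_1}\cdots\xi^r_{k_r},\chi_j\},\qquad\xi^m=L^{n_m}\chi.$$

Lemma 4 gives $|Y|\prec N^{r/2}$. We need a smaller bound for matrix elements. With $\phi,\psi$ unit vectors, we claim

$$\Lambda^2:=\sup_{\phi,\psi}\sum_{\mathbf k,j}|\langle\phi|Y_{\mathbf kj}|\psi\rangle|^2\prec N^{r-1/2}. \tag{17}$$

For $\xi=L^n\chi$ and a real unit vector $v$, the operator $v\cdot\xi$ is Hermitian or anti-Hermitian. Hence

$$\|v\cdot\xi\|^2=\tfrac12\Big\|\sum_{k,l}v_kv_l\{\xi_k,\xi_l\}\Big\|\le|(\{\xi_k,\xi_l\})|\prec\sqrt N.$$

The bound is uniform in $v$. By duality, $\sup_{\phi,\psi}\sum_k|\langle\phi|\xi_k|\psi\rangle|^2\prec\sqrt N$.

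Now expand $Y$ by the Leibniz rule. Since $r>1$, every term has a factor $\xi^1$ at its left end or a factor $\xi^r$ at its right end. The rest of the term has weight $(r-1)/2$. Summing first over the index of the end factor proves (17). This is the step that fails for $q=2$.

Condition on $J$, and fix $B$ with $\|B\|\le1$. The noncommutative Khintchine inequality in dimension $2^{N/2}$ gives

$$\mathbb E_Z\Big\|\sum B_{ij}X_{ij}\Big\|\le C\sqrt N\,\sigma|Y|.$$

As a function of $Z$, this norm is Lipschitz with constant $\sigma\Lambda$. The unit ball of matrices $B$ has a $\frac12$-net with at most $5^{2N^2}$ points. Gaussian concentration and a union bound yield

$$\mathbb E_Z\|X\|_*\le CN^{-1/2}\sigma|Y|+C\sigma\Lambda\prec N^{-1/4}.\qquad∎$$

## C The zero-temperature saddle point equation

**From (11) to (2).** Put $y_j=m_j/j!$. Then $\nu_b/b!=(y^{*r})_b$, where $*$ is convolution of sequences. For even $k$, (11) implies

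$$y_{k+2}\le\frac{(y^{*q})_k}{(k+1)(k+2)}.$$

Suppose that $y_j\le A^j/(j+1)^2$ for even $j\le k$. Since $m_j^2\le m_{j-1}m_{j+1}$, the same bound holds for odd $j<k$, up to an absolute constant. Then $(y^{*q})_k\le C_qA^k/(k+1)^2$, and the induction closes for large $A$. So the measure has an exponential moment.

Let $C(t)$ and $S(t)$ be the cosine transforms of the measure and of its $r$-fold convolution. Both are analytic in a strip around the real axis. Equation (11) therefore gives

$$C'(t)=-\int_0^tC(u)S(t-u)\,du$$

for all real $t$. Its Laplace transform is $\omega\hat g-1=-\hat g\,\widehat{g^r}$, which is (2).

**Decay.** Since $(1+y^2)^{-1}\ge e^{-y}$ for $y\ge0$, we have $\hat h(1/\tau)\ge\tau h(\tau)$ for $h=g$ and $h=g^r$. Equation (2) implies $\hat g\,\widehat{g^r}\le1$. Hence every solution satisfies

$$g(\tau)\le\min(1,\tau^{-2/q}). \tag{18}$$

In particular, its measure has no atom at zero.

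**Uniqueness.** Uniqueness of positive solutions at fixed temperature is due to He [8]. The following monotonicity argument is included for completeness, and we do not claim it as new.

For Laplace transforms of positive measures, Tonelli's theorem gives $\frac2\pi\int_0^\infty\hat h_1\hat h_2\,d\omega=\int_0^\infty h_1h_2\,d\tau$. If $g_1$ and $g_2$ solve (2), all four integrals $\int g_ag_b^r\,d\tau$ are finite by (18). Thus

$$0\le\int_0^\infty(g_1-g_2)(g_1^r-g_2^r)\,d\tau=\frac2\pi\int_0^\infty(\hat g_1-\hat g_2)\Big(\frac1{\hat g_1}-\frac1{\hat g_2}\Big)d\omega\le0.$$

It follows that $g_1=g_2$. ∎

## D Fluctuations at low temperature

**Two copies.** We use the commutation index theorem of [6]. For every fixed even $k$ and every state $\rho$,

$$\sum_{|A|=k}|\operatorname{Tr}\rho\chi_A|^2\le C_kN^{k/2}. \tag{19}$$

The operators $z_i=\chi_i\otimes\bar\chi_i$ are commuting Hermitian involutions. Let $e_k$ be their elementary symmetric polynomials, and put $S=e_1$. The left side of (19) is the expectation of $e_k$ in $\rho\otimes\bar\rho$.

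The recursion $Se_k=(k+1)e_{k+1}+(N-k+1)e_{k-1}$ shows that $k!N^{-k/2}e_k$ is a monic polynomial in $S/\sqrt N$ with bounded coefficients. By induction, all moments of $S/\sqrt N$ in $\rho\otimes\bar\rho$ are bounded, uniformly in $\rho$.

Fix $\alpha>0$, and let $P$ project on $|S|>N^{1/2+\alpha}$. Then, for every $D$,

$$\|e_q(1-P)\|\le CN^{q/2+q\alpha},\qquad\operatorname{Tr}P(\rho\otimes\bar\rho)\le C_DN^{-D}.$$

For any operator $W$ and $p\ge1$, this implies a bound in the Schatten norm:

$$\|P(W\otimes\bar W)\|_p\le(C_DN^{-D})^{1/2p}\|W\|_p^2. \tag{20}$$

Indeed, write $W=\|W\|_p\,\rho^{1/p}U$ with $U$ unitary, and put $Q=\rho\otimes\bar\rho$. The inequalities of Hölder and Jensen give

$$\|PQ^{1/p}\|_p^{2p}\le\operatorname{Tr}(PQ^{1/p}P)^p\le\operatorname{Tr}PQ.$$

**Derivatives.** Write $G_{ij}=Z_{ij}/Z$, with $Z_{ij}=\operatorname{Tr}e^{-(\beta-\tau)H}\chi_ie^{-\tau H}\chi_j$ and $Z=\operatorname{Tr}e^{-\beta H}$. A derivative $\partial_{I_1}\cdots\partial_{I_k}Z_{ij}$ with respect to $\gamma$ is $\sigma^k$ times an integral, of total measure $\beta^k$, of traces of words. Each word consists of unitaries and $k+2$ factors $e^{-tH}$ of total length $\beta$. By Hölder's inequality each trace is at most $Z$ in modulus. The same holds for derivatives of $Z$, so

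$$|\partial_{I_1}\cdots\partial_{I_k}G_{ij}|\le C(\beta\sigma)^k. \tag{21}$$

The sum over $I_1,\dots,I_k$ of the squared modulus of such a trace is the trace of the doubled word, with $e_q$ inserted $k$ times. Rotate this word so that its longest exponential comes last. Working from the left, replace each $e_q$ by $e_q(1-P)$.

Each error term contains one factor $P$. It is followed by a sum of at most $N^{qk}$ operators $W\otimes\bar W$, where $W$ has Euclidean length $\ell\ge\beta/(k+2)$. Apply (20) with $p=\beta/\ell$, using $\|W\|_p\le Z^{1/p}$, and apply Hölder's inequality to the remaining factors. For large $D$, the errors are at most $CZ^2$.

The main term is at most $CN^{k(q/2+q\alpha)}Z^2$. By Minkowski's inequality and the quotient rule, for every realization,

$$\sum_{I_1,\dots,I_k}|\partial_{I_1}\cdots\partial_{I_k}G_{ij}|^2\le C(\varepsilon N^{q\alpha/2})^{2k}. \tag{22}$$

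**Hermite expansion.** Let $\Pi_k$ project on Hermite polynomials of degree $k$ in the couplings, and choose $\alpha=\delta/q$. By (22) and the Gaussian Poincaré inequality of order $K$, the remainder $G_{ij}-\sum_{k<K}\Pi_kG_{ij}$ has $L^2$ norm $O(N^{-K\delta/2})$.

All its moments are bounded, by $|G_{ij}|\le1$ and hypercontractivity. Interpolation then makes its $L^p$ norm smaller than any prescribed power of $N$, once $K$ is large enough.

For the terms that remain,

$$\|\Pi_kG_{ij}\|_{L^2}^2=\frac1{k!}\sum_{I_1,\dots,I_k}|\mathbb E\,\partial_{I_1}\cdots\partial_{I_k}G_{ij}|^2.$$

The symmetries $\chi_l\to-\chi_l$ make a summand vanish unless every site occurs an even number of times among $i,j,I_1,\dots,I_k$. There are $O(N^{qk/2})$ such tuples for $i=j$, and $O(N^{qk/2-1})$ for $i\ne j$. With (21) and hypercontractivity,

$$\|\Pi_kG_{11}\|_{L^p}\le C\varepsilon^k,\qquad\|\Pi_kG_{12}\|_{L^p}\le C\varepsilon^kN^{-1/2}.$$

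The same selection rule gives $\Pi_1G_{11}=\Pi_0G_{12}=\Pi_1G_{12}=0$. In $\Pi_2G_{12}$ it leaves only the monomials $J_{1A}J_{2A}$, whose coefficients are equal by permutation symmetry. Thus $\Pi_2G_{12}=cT_{12}$, which proves (6).

The bound $|c|\le C\beta^2$ follows from (21). Exchanging sites 1 and 2 shows that $c$ is real. Then $\operatorname{Re}G_{12}(0)=0$ gives $c(0)=0$.

**The slope of $c$.** A rotation by $\pi/4$ shows that $(T_{12},\operatorname{Re}G_{12})$ has the law of $\frac12(T_{11}-T_{22},\,G_{11}-G_{22})$. Let $H_I$ denote the terms of (1), and put

$$\theta_I=\mathbf 1_{1\in I}-\mathbf 1_{2\in I},\qquad V=\sum_I\theta_IH_I.$$

Then $T_{11}-T_{22}=4\sum\theta_IJ_I^2$ and $(G_{11}-G_{22})'(0)=2\langle V\rangle$. Gaussian integration by parts gives

$$c'(0)\,\mathbb ET_{12}^2=2\sigma^2\,\mathbb E\Big[\sum_I\theta_I^2\langle H_I\rangle-\beta(V;V)\Big],$$

where $(V;V)\ge0$ is the connected Duhamel correlator.

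Drop the last term and use $\mathbb ET_{12}^2=16\sigma^4\binom{N-2}{r}$. Since $\mathbb E\langle H\rangle\le0$, we obtain $c'(0)\le q\,\mathbb E\langle H\rangle/N$.

For $\beta\ge1$, convexity of $\log Z$ gives $-\mathbb E\langle H\rangle\ge\mathbb E\log(2^{-N/2}\operatorname{Tr}e^{-H})$. By Theorem 1.1 of [8], the right side divided by $N$ converges to the Schwinger–Dyson pressure, which is strictly positive. This completes the proof of Theorem 3. ∎

## References

1. S. Sachdev and J. Ye, Phys. Rev. Lett. 70 (1993) 3339; A. Kitaev, KITP talks (2015).
2. I. Aref'eva, M. Khramtsov, M. Tikhanovskaya and I. Volovich, *Replica-nondiagonal solutions in the SYK model*, arXiv:1811.04831.
3. G. Gur-Ari, R. Mahajan and A. Vaezi, *Does the SYK model have a spin glass phase?*, arXiv:1806.10145.
4. C. L. Baldwin and B. Swingle, *Quenched vs annealed: glassiness from SK to SYK*, arXiv:1911.11865.
5. H. Wang, D. Bagrets, A. L. Chudnovskiy and A. Kamenev, *On the replica structure of Sachdev-Ye-Kitaev model*, arXiv:1812.02666.
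6. E. R. Anschuetz, C.-F. Chen, B. T. Kiani and R. King, *Strongly interacting fermions are non-trivial yet non-glassy*, arXiv:2408.15699.
7. D. Gamarnik, F. Pernice, A. Schmidhuber and A. Zlokapa, *The free energy limit of the SYK model at high temperature*, arXiv:2605.02768.
8. Y. He, *Free energy and spectral edge of the SYK model*, arXiv:2607.18998.
9. A. Schmidhuber and A. Zlokapa, *Polynomial-time classical algorithms for mean-field models up to the glass transition*, arXiv:2610.06807.
10. A. Anshu, S. Arunachalam, S. Chen and Y. Hwang, *Learning SYK Hamiltonians*, arXiv:2610.02178.
11. S. Xu, L. Susskind, Y. Su and B. Swingle, *A sparse model of quantum holography*, arXiv:2008.02303.
12. B. Swingle, *Single-instance observables in the Sachdev-Ye-Kitaev model*, arXiv:2609.16130.
13. W. Pusz and S. L. Woronowicz, Commun. Math. Phys. 58 (1978) 273.
14. M. B. Hastings and R. O'Donnell, *Optimizing strongly interacting fermionic Hamiltonians*, arXiv:2110.10701.
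15. P. Horsch and W. von der Linden, Z. Phys. B 72 (1988) 181.
16. R. Ahlswede and A. Winter, IEEE Trans. Inf. Theory 48 (2002) 569.
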